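\documentclass{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exemple}[thm]{Example}
\newtheorem*{extA}{Theorem A}
\newtheorem*{extB}{Theorem B}

\begin{document}
\title[Wave systems in higher dimensions]{Soliton resolution for radial energy-critical wave systems in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of wave systems on $\RR^{1+N}$, $N\geq4$, coupled by the gradient of an arbitrary energy-critical homogeneous potential. We prove that global and type II solutions are bounded in the energy space and split, along every sequence of times up to extraction, into a radiation term and rescaled stationary solutions. Under two conditions on the stationary energies, the splitting holds for all times. We also prove that nonradiative solutions are stationary. These results were conjectured by Duyckaerts and Roy, who treated dimension three.

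The proof needs neither a classification nor any nondegeneracy of the stationary solutions. It rests on a self-similar Morawetz identity, used in both time directions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
Let $N\geq4$ and $m\geq1$. We consider radial, $\RR^m$-valued solutions of
\begin{equation}\label{NLW}
\partial_{tt}u-\Delta u=f(u),\qquad x\in\RR^N,
\end{equation}
in the energy space $\HH=\dot H^1_{rad}\times L^2_{rad}$. Unless otherwise stated, we assume
\begin{equation}\tag{A1}\label{A1}
f=\nabla F,\qquad F\in C^1(\RR^m,\RR),\qquad F(\lambda z)=\lambda^{2q}F(z)\ \ (\lambda>0),\qquad q=\tfrac N{N-2}.
\end{equation}
No sign condition is imposed on $F$. A \emph{solution} on an interval $I$ is a distributional solution such that $\vec u=(u,\partial_tu)\in C^0(I,\HH)$ and the energy
$$E(u)=\int\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2-F(u)\,dx$$
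is constant. The solutions given by the usual Cauchy theories have these properties, and we will use no others.

Let $\ZZZ$ be the set of nonzero $Q\in\dot H^1_{rad}$ with $-\Delta Q=f(Q)$, and let $Q_{(\lambda)}=\lambda^{1-N/2}Q(\cdot/\lambda)$. Multiplying the equation by $Q$ and using the Sobolev inequality, we get
\begin{equation}\label{EQ}
E(Q)=\tfrac1N\|\nabla Q\|_{L^2}^2\geq c>0,\qquad Q\in\ZZZ .
\end{equation}

\subsection{Scalar case and dimension three}
For $m=1$ and $f(u)=|u|^{4/(N-2)}u$, the set $\ZZZ$ consists of the rescalings of $\pm W$, where $W$ is the Aubin--Talenti function.

\begin{extA}
In this scalar case, a radial solution that is bounded in $\HH$ is asymptotically, for all times, the sum of a radiation term and of finitely many decoupled rescalings of $\pm W$.
\end{extA}

This is due to Duyckaerts, Kenig and Merle for odd $N$ \cite{DKM13,DKM23}, to the same authors with Martel for $N=4$ \cite{DKMM} and with Collot for $N=6$ \cite{CDKM1}, and to Jendrej and Lawrie for all $N\geq4$ \cite{JL}. Without symmetry, the resolution along one sequence of times is proved in \cite{DJKM} for $N=3,4,5$. Chen, Holmer and Shen \cite{CHS} obtain it along arbitrary sequences for bounded global solutions when $N=3$. All these works concern a single equation.

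Duyckaerts and Roy \cite{DR} proved the resolution for radial systems in dimension three. Their argument uses an exterior energy bound that is specific to this dimension. In \cite[Section 8]{DR} they conjecture that their all-time resolution and rigidity theorems hold for $N=4$. For $N\geq5$ and potential nonlinearities, they conjecture both resolution theorems and a weaker form of rigidity.

The known proofs of Theorem A for $N\geq4$ use the sign of the solution, or the nondegeneracy of $W$ and the explicit interaction between consecutive bubbles. For a system, $\ZZZ$ is unknown, its elements may be degenerate, and the leading interaction may vanish. Our goal is to prove the conjectures by an argument that uses none of this information.

\subsection{Convergence for every sequence of times}
We denote by $\vec S_L(t)$ the free wave flow.

\begin{thm}\label{T:seq}
Assume \eqref{A1}. Let $u$ be a solution on $[0,T_+)$ such that
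$$T_+=\infty,\qquad\text{or}\qquad T_+<\infty\ \text{ and }\ \liminf_{t\to T_+}\|\vec u(t)\|_\HH<\infty .$$
Then $\vec u$ is bounded in $\HH$, and there exists $(v_0,v_1)\in\HH$ with the following property. Define
\begin{itemize}
\item if $T_+=\infty$: $\vec v(t)=\vec S_L(t)(v_0,v_1)$, $\ell(t)=t$, $E_*=E(u)-\frac12\|(v_0,v_1)\|_\HH^2$;
\item if $T_+<\infty$: $\vec v(t)=(v_0,v_1)$, $\ell(t)=T_+-t$, $E_*=E(u)-E(v_0,v_1)$.
\end{itemize}
Every sequence $t_n\to T_+$ has a subsequence along which
\begin{equation}\label{seq}
\vec u(t_n)=\vec v(t_n)+\sum_{j=1}^J\big((Q_j)_{(\lambda_{j,n})},0\big)+o(1)\quad\text{in }\HH,
\end{equation}
where $J\geq0$, $Q_j\in\ZZZ$, $\sum_jE(Q_j)=E_*$ and $\lambda_{1,n}\ll\dots\ll\lambda_{J,n}\ll\ell(t_n)$.
\end{thm}

In particular, by \eqref{EQ}, a global solution satisfies $\lim_{t\to\infty}\|\vec u(t)\|_\HH^2\leq NE(u)$. Moreover $J=0$ if and only if $E_*=0$. In that case $u$ scatters if $T_+=\infty$, and $\vec u(t)$ has a limit in $\HH$ if $T_+<\infty$. The latter cannot happen at the blow-up time of a well-posed Cauchy problem.

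\subsection{Resolution for all times}
The following two assumptions are those of \cite{DR}:
\begin{gather}
\tag{A2}\label{A2}\text{the set }E(\ZZZ)\text{ is finite;}\\
\tag{A3}\label{A3}\text{no element of }E(\ZZZ)\text{ is a sum of two or more elements of }E(\ZZZ).
\end{gather}
Repetitions are allowed in the sums of \eqref{A3}.

\begin{thm}\label{T:cont}
Assume \eqref{A1}, \eqref{A2} and \eqref{A3}. There is a set $K\subset\ZZZ$, compact in $\dot H^1$, with the following property. For $u$ as in Theorem \ref{T:seq}, there exist $J\geq0$, continuous functions $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll\ell(t)$, and $Q_j(t)\in K$ with $E(Q_j(t))$ independent of $t$, such that
$$\vec u(t)=\vec v(t)+\sum_{j=1}^J\big((Q_j(t))_{(\lambda_j(t))},0\big)+o(1)\quad\text{in }\HH,\qquad t\to T_+ .$$
If $K$ is a retract of one of its neighbourhoods in $\dot H^1_{rad}$, the $Q_j$ can be chosen continuous.
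\end{thm}

The three-dimensional statement in \cite{DR} asserts the continuity of the $Q_j$ without the last hypothesis. We do not claim this.

\subsection{Rigidity}
\begin{thm}\label{T:rig}
\begin{enumerate}
\item Assume \eqref{A1}. Let $u$ be a solution on $\RR$ such that
$$\forall A\in\RR,\qquad\lim_{t\to\pm\infty}\int_{|x|>|t|+A}|\nabla_{t,x}u|^2dx=0.$$
Then $u$ is stationary.
\item Let $N=4$, and let $f\in C^1(\RR^m,\RR^m)$ be positively homogeneous of degree $3$, not necessarily a gradient. Let $R\geq0$ and $\vec u\in C^0(\RR,\HH)$. Assume that $u$ solves \eqref{NLW} on $\{|x|>R+|t|\}$ and that
$$\lim_{t\to\pm\infty}\int_{|x|>R+|t|}|\nabla_{t,x}u|^2dx=0.$$
Then $\partial_tu=0$ on $\{|x|>R+|t|\}$.
\end{enumerate}
\end{thm}

For $N\geq5$, part (1) is false without a potential, and part (2) is false even for the scalar equation; see \cite[Section 8]{DR}.

\subsection{Examples}
If $F\leq0$, then $\ZZZ$ is empty and every global solution scatters. For the scalar focusing equation, Theorem \ref{T:cont} gives another proof of Theorem A for $N\geq4$. The novelty that we claim is the case of systems.

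\begin{exemple}
Let $f(u)=|u|^{4/(N-2)}u$ on $\RR^m$, which includes the complex-valued equation. If $Q\in\ZZZ$, then $r^{N-1}Q\wedge Q'$ is constant and integrable for $dr/r$, hence zero. By ODE uniqueness $Q$ takes its values in a line, so $Q=\omega W_{(\lambda)}$ with $|\omega|=1$. Thus \eqref{A2} and \eqref{A3} hold, and the set $K$ of Section \ref{S:cont} is a sphere. We obtain
$$\vec u(t)=\vec v(t)+\sum_{j=1}^J\big(\omega_j(t)W_{(\lambda_j(t))},0\big)+o(1),$$
with continuous $\lambda_j$ and $\omega_j$.
\end{exemple}

\begin{exemple}
Let $N\in\{3,4\}$, $p=\frac{N+2}{N-2}$ and $f(u_1,u_2)=(u_1^p,pu_1^{p-1}u_2)$. Let $Y$ be the ground state of $-\Delta-pW^{p-1}$, with negative eigenvalue $-\mu^2$. Then $(W,e^{\mu t}Y)$ is a global unbounded solution. So the boundedness of global solutions fails without a potential, which answers a question raised in the introduction of \cite{DR}.
\end{exemple}

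\subsection{Comments on the proofs}
The three theorems under \eqref{A1} follow from one local statement, Theorem \ref{T:local}. It says that a solution which carries almost no energy across a cylinder $|x|=R$ is close to a multi-bubble inside the cylinder.

To prove it we write the self-similar Morawetz identity, minus the energy identity, in a forward and in a backward cone. When the two are added, the virial terms at the central time cancel. The kinetic energy near this time is then bounded by a second moment of the energy, together with lateral fluxes. Two facts about linear nonradiative waves close the estimate. First, the only scale-invariant one, the even-dimensional resonance, produces a flux of the favourable sign. Second, they are all too singular at the origin to have a finite Morawetz integral; this is where $N\geq4$ is needed.

Several ingredients come from earlier work.
\begin{itemize}
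\item The Morawetz identity originates in the theory of wave maps (see \cite{ST}) and was brought to the semilinear equation in \cite{DJKM}. Estimates on both sides of a given time are central in \cite{JL}, and in \cite{CHS}, whose two-ended argument also avoids nondegeneracy.
\item Integration along characteristics goes back at least to \cite{CTZ}. The concavity argument is due to Levine \cite{Le}, and was used for global solutions in \cite{DKM13,DR}.
\item The polynomial structure of linear nonradiative waves and the resonance are known \cite{CKS,KLLS,CDKM2}. Comparison with a linear limit at each scale is modelled on \cite{Si}.
\item The connectedness argument of Section \ref{S:cont} is a variant of \cite[Section 7]{DR}.
\end{itemize}

\subsection{Outline of the paper}
Section \ref{S:prelim} contains elementary estimates and the Morawetz identity. Section \ref{S:small} studies small solutions with little radiation, and Section \ref{S:local} proves the local statement. Theorems \ref{T:seq}, \ref{T:rig} and \ref{T:cont} are proved in Sections \ref{S:seq}, \ref{S:rig} and \ref{S:cont}.

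\section{Notations and preliminaries}\label{S:prelim}
\subsection{Notations}
We normalize the measure so that $dx=r^{N-1}dr$, and set
$$\alpha=\tfrac{N-2}2\geq1,\quad\kappa=\alpha^2-\tfrac14,\quad w=r^\alpha u,\quad\phi=r^{1/2}w,\quad V(z)=\tfrac{\alpha^2}2|z|^2-F(z).$$
For $r>0$, equation \eqref{NLW} is equivalent to each of
\begin{equation}\label{w}
w_{tt}-w_{rr}-\frac{w_r}r+\frac{\nabla V(w)}{r^2}=0,\qquad\phi_{tt}-\phi_{rr}=-h,\quad h=r^{-3/2}(\kappa w-f(w)).
\end{equation}
We also call $w$ a solution. The scaling is $w\mapsto w(t/\lambda,r/\lambda)$. Let
\begin{gather*}
e=\tfrac12|w_t|^2+\tfrac12|w_r|^2+r^{-2}V(w),\qquad\nn=|w_t|^2+|w_r|^2+r^{-2}|w|^2,\\
E_{a,b}(t)=\int_a^be\,r\,dr,\qquad\|w(t)\|^2_{a,b}=\int_a^b\nn\,r\,dr.
\end{gather*}
Then $E(u)=E_{0,\infty}$ and $\|\vec u\|_\HH\approx\|w\|_{0,\infty}$. For $b\geq2a$, the one-dimensional Sobolev inequality gives
\begin{equation}\label{sob}
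\sup_{[a,b]}|w|\leq C\|w\|_{a,b},\qquad\int_a^b|F(w)|\frac{dr}r\leq C\|w\|_{a,b}^{2q}.
\end{equation}
We fix $\delta_0\in(0,1]$ such that $V(z)\geq|z|^2/4$ for $|z|\leq\delta_0$. Note that $|h|\leq Cr^{-3/2}|w|$ where $|w|\leq1$.

Let $\phi^\pm=\phi_t\pm\phi_r$. Since $w$ and $h$ are continuous for $r>0$, we can integrate along characteristics. For $r<r'$,
\begin{equation}\label{char}
\phi^\pm(t,r)=\phi^\pm\big(t\mp(r'-r),r'\big)\mp\int_r^{r'}h\big(t\mp(s-r),s\big)ds .
\end{equation}
Locally, $\phi^\pm$ is therefore an $L^2$ function of $t\pm r$ plus a continuous function, and it has $L^2_{loc}$ traces on all non-characteristic lines. By mollification, the identities
\begin{equation}\label{laws}
\begin{aligned}
\partial_t(re)&=\partial_r(rw_t\cdot w_r),\\
\partial_t(rw_t\cdot w_r)&=\partial_r(r\tilde e)+\tfrac12|w_r|^2-\tfrac12|w_t|^2-r^{-2}V(w),
\end{aligned}
\end{equation}
where $\tilde e=e-2r^{-2}V(w)$, can be integrated over polygons in $\{r>0\}$. Since the total energy is conserved, $\frac d{dt}E_{0,R}=Rw_t\cdot w_r(t,R)$.

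\subsection{Small solutions}
\begin{lem}\label{L:ext}
Let $0<8r_1\leq r_2\leq\infty$. If $\|w(0)\|_{r_1,r_2}$ is small enough, then
$$\|w(t)\|_{r_1+|t|,r_2-|t|}\leq C\|w(0)\|_{r_1,r_2}$$
for all $t$ in the interval of existence with $|t|\leq r_2/4$.
\end{lem}
\begin{proof}
As long as $|w|\leq\delta_0$ in this region, we have $e\approx\nn$ and $|w_t\cdot w_r|\leq e$. Then $E_{r_1+|t|,r_2-|t|}(t)\leq E_{r_1,r_2}(0)$ by \eqref{laws}. We conclude by \eqref{sob} and continuity.
\end{proof}

In the next lemma, $r$ plays the role of the evolution variable.

\begin{lem}\label{L:side}
Let $\beta\in(0,1)$, $r_0>0$, $l\geq0$, and
$$\nu=\sup_{|t|\leq l+r_0}|w(t,r_0)|+r_0^{-1/2}\int_{|t|\leq l+r_0}|\phi_r(t,r_0)|dt.$$
If $\nu$ is small enough in terms of $\beta$, then $|w|\leq C_\beta\nu$ on $\{\beta r_0\leq r\leq r_0,\ |t|\leq l+r\}$.
\end{lem}
\begin{proof}
Assume $r_0=1$, and let $M(r)=\sup_{|t|\leq l+r}|w(t,r)|$. D'Alembert's formula for $\phi_{rr}-\phi_{tt}=h$ gives $M(r)\leq C_\beta(\nu+\int_r^1M)$ as long as $M\leq1$. The result follows from Gronwall's lemma and continuity.
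\end{proof}

\subsection{An averaged a priori bound}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\lambda$ be a constant or $\lambda=2t$, and put $U=\chi(r/\lambda)u$ and $y=\|U\|^2_{L^2}$. Assume $\|w(t)\|_{\lambda,2\lambda}\leq1$. By \eqref{sob}, all the errors due to the cut-off are $O(1)$. Since $z\cdot f(z)=2qF(z)$,
$$y''=2(q+1)\|U_t\|_{L^2}^2+2(q-1)\|\nabla U\|_{L^2}^2-4qE_{0,\lambda}+O(1).$$
We have $y'^2\leq4y\|U_t\|^2_{L^2}$. With $\gamma=(q-1)/4$, and omitting the first term on the right when $y=0$, we get
\begin{equation}\label{levine}
y''\geq(1+\gamma)\frac{y'^2}y+(q-1)\|\vec U\|_\HH^2-4qE_{0,\lambda}-C .
\end{equation}

\begin{lem}\label{L:apriori}
There are constants $\Lambda\geq3$ and $C$ with the following property. Let $w$ be a solution on $[-\Lambda\lambda,\Lambda\lambda]$ such that $\|w(t)\|_{\lambda,2\lambda}\leq1$ and $E_{0,\lambda}(t)\leq D$ on this interval. Then $D\geq-C$ and
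$$\int_{-\lambda}^\lambda\|w(t)\|_{0,\lambda}^2dt\leq C(1+|D|)\lambda.$$
\end{lem}
\begin{proof}
Assume $\lambda=1$ and let $D'=4qD+C$, with $C$ as in \eqref{levine}. By the Poincar\'e inequality, $y''\geq(1+\gamma)y'^2/y+cy-D'$.

Suppose that $y(t_0)>2\max(D',0)/c$ for some $|t_0|\leq2$. Reversing time if necessary, assume $y'(t_0)\geq0$. Then $y$ increases after $t_0$, and $z=y^{-\gamma}$ satisfies $z''\leq-\gamma cz/2$ and $z'(t_0)\leq0$. So $z$ vanishes within time $\pi/\sqrt{2\gamma c}$. This is impossible if $\Lambda=3+\pi/\sqrt{2\gamma c}$.

Hence $y\leq2\max(D',0)/c$ on $[-2,2]$. Integrating $y''\geq(q-1)\|\vec U\|_\HH^2-D'$ against a nonnegative test function equal to $1$ on $[-1,1]$, we obtain $D'\geq0$ and the bound.
\end{proof}

\subsection{The Morawetz identity}
For $T>0$, set $\tau=t+T$, $\rho=\sqrt{\tau^2-r^2}$, $A=\tau/\rho-1$ and $B=r/\rho$. Define
\begin{gather*}
\PP_T(t)=\int_0^{\tau/2}(Ae+Bw_t\cdot w_r)\,r\,dr,\\
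\Pi=\tfrac12e+w_t\cdot w_r-\tfrac1{\sqrt3}\big(w_t+\tfrac12w_r\big)\cdot(w_t+2w_r).
\end{gather*}

\begin{lem}\label{L:mor}
If $w$ is a solution on $[0,t_*]$, then
$$\PP_T(0)-\PP_T(t_*)=\int_0^{t_*}\!\!\int_0^{\tau/2}\frac{|\tau w_t+rw_r|^2}{\rho^3}r\,dr\,dt+2\int_{T/2}^{(t_*+T)/2}\Pi(2r-T,r)\,r\,dr.$$
\end{lem}
\begin{proof}
We have $A_t=-r^2/\rho^3$, $B_r=\tau^2/\rho^3$, $A_r=-B_t=r\tau/\rho^3$ and $A_t+B_r=B/r$. By the last relation, the terms in $V$ cancel when we combine the two identities \eqref{laws}:
$$\partial_t\big[r(Ae+Bw_t\cdot w_r)\big]-\partial_r\big[r(Aw_t\cdot w_r+B\tilde e)\big]=-r\rho^{-3}|\tau w_t+rw_r|^2.$$
We integrate over $0<r<\tau/2$. A cut-off at $r\approx\eps$ produces an error that tends to $0$ with $\eps$, because $|A|+|B|\leq Cr/\tau$ and $\vec u\in C^0(\HH)$. On the line $r=\tau/2$ we have $B=1/\sqrt3$ and $A=2B-1$, so that
$$Aw_t\cdot w_r+B\tilde e+\tfrac12(Ae+Bw_t\cdot w_r)=-\Pi.$$
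This gives the lateral term.
\end{proof}

\section{Small solutions with little radiation}\label{S:small}
Let $w$ be a solution on $[-3R,3R]$. We measure the radiation through $r=R$ by the scale-invariant quantity
$$\eta=\eta(w,R)=\Big(\int_{-3R}^{3R}\nn(t,R)\,R\,dt\Big)^{1/2}.$$
Let $G^\pm(\sigma)=\phi^\pm(\sigma\mp R,R)$ for $|\sigma\mp R|\leq3R$, and $G^\pm=0$ elsewhere. Then $\|G^\pm\|_{L^2}\leq C\eta$. By \eqref{char}, for $r\leq R$ and $|t|\leq2R+r$,
\begin{equation}\label{G}
\phi^\pm(t,r)=G^\pm(t\pm r)\mp\int_r^Rh\big(t\mp(s-r),s\big)ds.
\end{equation}
Lemma \ref{L:side} and \eqref{G} show that, if $\eta$ is small in terms of $\beta\in(0,1)$,
\begin{equation}\label{outer}
\sup_{|t|\leq2R}\Big(\sup_{\beta R\leq r\leq R}|w(t,r)|+\|w(t)\|_{\beta R,R}\Big)\leq C_\beta\eta.
\end{equation}

When $R=2^L$, we let $\BB_j=\{2^j\leq r\leq2^{j+1},\ |t|\leq2r\}$ and
$$a_j=\sup_{\BB_j}|w|\quad(0\leq j<L),\qquad a_j=0\quad(j\geq L),\qquad\hat a_j=\sum_{i\geq j}2^{(j-i)/2}a_i.$$
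The characteristics in \eqref{G} do not leave the region $|t|\leq2r$. So, if all the $a_j$ are at most $1$,
\begin{equation}\label{point}
r\,\nn\leq C\big(|G^+(t+r)|^2+|G^-(t-r)|^2+2^{-j}\hat a_j^2\big)\quad\text{on }\BB_j,\ \ 0\leq j<L.
\end{equation}
We will integrate \eqref{point} along horizontal lines, vertical lines, and the lines $t=\pm(2r-T)$. Along any of them, the total contribution of $G^\pm$ is $O(\eta^2)$.

\subsection{Linear limits}
The equation linearized at $0$ is
\begin{equation}\label{lin}
P_{tt}-P_{rr}-r^{-1}P_r+\alpha^2r^{-2}P=0.
\end{equation}
Suppose that $P\neq0$ solves \eqref{lin} on $\RR\times(0,\infty)$ and is a polynomial in $t$, with leading term $t^dp(r)$. Then $p$ is a combination of $r^\alpha$ and $r^{-\alpha}$. Moreover, by equivalence of norms on polynomials, $r^d|p(r)|\leq C\sup_{|t|\leq2r}|P(t,r)|$. Therefore
\begin{equation}\label{lead}
|P|\leq Cr^{1/4}\text{ for }r\geq1,\ |t|\leq2r\quad\Longrightarrow\quad p=cr^{-\alpha},\ \ c\neq0,\ \ d\leq\alpha+\tfrac14.
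\end{equation}

\begin{lem}\label{L:lin}
Let $R_n\to\infty$ and $0<\nu_n\to0$, and let $w_n$ be solutions on $[-3R_n,3R_n]$. Assume that $|w_n|\leq\min(1,\nu_nr^{1/4})$ for $1\leq r\leq R_n$, $|t|\leq2r$, and that $G_n^\pm/\nu_n\to0$ in $L^1_{loc}(\RR)$. Then, along a subsequence,
$$\frac{w_n}{\nu_n}\to P,\qquad\frac{\phi_n^\pm-G_n^\pm(t\pm r)}{\nu_n}\to(\partial_t\pm\partial_r)(r^{1/2}P)$$
locally uniformly on $\RR\times(0,\infty)$, where $P$ solves \eqref{lin} and is a polynomial in $t$.
\end{lem}
\begin{proof}
\emph{Step 1. Compactness.} Fix $r_0\geq1$. By \eqref{G}, the quantity $\nu$ of Lemma \ref{L:side}, with $l=r_0$, is $O(\nu_n)$. So $w_n/\nu_n$ is bounded on compact sets, and so are the integrals in \eqref{G} divided by $\nu_n$. Thus $\phi_n/\nu_n$ is the sum of
$$\frac1{2\nu_n}\Big(\int_0^{t+r}G_n^++\int_0^{t-r}G_n^-\Big),$$
which tends to $0$ locally uniformly, and of a locally uniformly Lipschitz function. By Ascoli's theorem, a subsequence converges locally uniformly to some $\Phi=r^{1/2}P$.

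Since $f(z)=o(|z|)$ at $0$, we have $h_n/\nu_n\to\kappa r^{-2}\Phi$ locally uniformly. Far along the characteristics, $|h_n|\leq C\nu_ns^{-5/4}$. Hence the integrals in \eqref{G}, divided by $\nu_n$, converge locally uniformly, and
\begin{equation}\label{Phi}
(\partial_t\pm\partial_r)\Phi(t,r)=\mp\kappa\int_r^\infty\Phi\big(t\mp(s-r),s\big)\frac{ds}{s^2}.
\end{equation}
In particular $P$ solves \eqref{lin}.

\emph{Step 2. The limit is a polynomial.} Fix $\beta,l>0$ and let $\Omega=\{r>\beta,\ |t|<l+r\}$. The characteristics in \eqref{Phi} issued from $\Omega$ stay in $\Omega$, and $|\Phi|\leq Cr^{3/4}$ there. By induction, $\partial_t^k\Phi$ exists, satisfies \eqref{Phi}, and is $O(r^{3/4-k})$ on $\Omega$.

Let $k\geq1$, $\theta=k-3/4$, and $S=\sup_\Omega r^\theta|\partial_t^k\Phi|$. By \eqref{Phi}, we have $|(\partial_t+\partial_r)\partial_t^k\Phi|\leq\kappa Sr^{-\theta-1}/(\theta+1)$. Integrating from infinity along an outgoing characteristic gives $S\leq\kappa S/(\theta(\theta+1))$. So $S=0$ as soon as $\theta(\theta+1)>\kappa$, for any $\beta$ and $l$.
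\end{proof}

\subsection{Sign of the flux}
Let $\Pi_j^T=2\int_{2^j}^{2^{j+1}}\Pi(2r-T,r)\,r\,dr$.

\begin{lem}\label{L:flux}
There exist $c_0,\delta_1,C>0$ and an integer $b$, with $2^b\geq4\Lambda$, such that the following holds. Assume $R=2^L$, $\sup_ja_j\leq\delta_1$ and $\eta\leq\delta_1^2$. Then, for $k\geq0$ and $0\leq T\leq2^{k+1}$,
$$\sum_{k+b\leq j<L-b}\Pi^T_j\geq c_0\sum_{k+b\leq j<L-b}a_j^2-\frac{c_0}2\sum_{j\geq k}a_j^2-C\eta^2.$$
\end{lem}
\begin{proof}
\emph{Step 1. The resonance.} If $N$ is odd, take $c_0=1$. If $N$ is even, let $\mathsf T$ be the Chebyshev polynomial of degree $\alpha$. It satisfies
$$(1-s^2)\mathsf T''-s\mathsf T'+\alpha^2\mathsf T=0,\qquad(1-s^2)\mathsf T'^2+\alpha^2\mathsf T^2=\alpha^2.$$
By the first identity, $P=c\,\mathsf T(t/r)$ solves \eqref{lin} for each $c\in\RR^m$. Let $\Pi_L$ be $\Pi$ with $V(z)$ replaced by $\alpha^2|z|^2/2$. On the line $t=2r$ we have $P_t+P_r/2=0$, so the second identity gives
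$$r^2\Pi_L(P)=\tfrac14|c|^2\big(\alpha^2\mathsf T(2)^2-3\mathsf T'(2)^2\big)=\tfrac14\alpha^2|c|^2.$$
Since $\sup_{\BB_0}|P|=|c|\mathsf T(2)$, we obtain
\begin{equation}\label{res}
2\int_1^2\Pi_L(P)(2r,r)\,r\,dr=c_0\sup_{\BB_0}|P|^2,\qquad c_0:=\frac{\alpha^2\log2}{2\mathsf T(2)^2}.
\end{equation}

\emph{Step 2. Reduction to one block.} Let $g_i^2=\sum_\pm\int_{2^i\leq|\sigma|\leq2^{i+1}}|G^\pm|^2$ and
$$\nu_j=\sup_{i\geq k}2^{-|i-j|/4}a_i+\delta_1^{-1}\sup_{i\in\mathbb Z}2^{-|i-j|/4}g_i.$$
Then $\nu_j\leq C\delta_1$, and $\sum_j\nu_j^2\leq C_1(\sum_{i\geq k}a_i^2+\delta_1^{-2}\eta^2)$ with $C_1$ independent of $\delta_1$ and $b$. It is therefore enough to find $\delta_1$ and $b$ such that
\begin{equation}\label{one}
\Pi^T_j\geq c_0a_j^2-\frac{c_0}{2C_1}\nu_j^2,\qquad k+b\leq j<L-b.
\end{equation}
This is trivial when $\nu_j=0$.

\emph{Step 3. Compactness.} Suppose that \eqref{one} fails for $\delta_1=1/n$ and $b=n$, for all large $n$. Rescale each counterexample so that the bad block becomes $\BB_0$, and call $\nu_n$ the corresponding value of $\nu_j$. We obtain solutions $w_n$ with $R_n\to\infty$, $T_n\to0$ and $\nu_n\to0$. They satisfy $|w_n|\leq\nu_nr^{1/4}$ for $1\leq r\leq R_n$, and $|w_n|\leq2\nu_nr^{-1/4}$ for $2^{-n}\leq r\leq1$, whenever $|t|\leq2r$. Furthermore $g_i\leq2^{|i|/4}\nu_n/n$. Hence $G_n^\pm/\nu_n\to0$ in $L^1_{loc}(\RR)$ and in $L^2_{loc}(\RR\setminus\{0\})$.

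Lemma \ref{L:lin} gives a polynomial limit $P$, with $|P|\leq2\max(r,1/r)^{1/4}$ for $|t|\leq2r$. If $P\neq0$, then \eqref{lead} and the bound as $r\to0$ show that its degree satisfies $|d-\alpha|\leq1/4$. So $N$ is even and $d=\alpha$. In that case we choose $c$ so that $P-c\,\mathsf T(t/r)$ has smaller degree. It satisfies a bound of the same form, so it vanishes.

In all cases $P$ satisfies the equality in \eqref{res}. On the segments $t=2r-T_n$, $1\leq r\leq2$, both $t+r$ and $t-r$ stay away from $0$. So the derivatives of $w_n/\nu_n$ converge in $L^2$ there. Also $F(w_n)=o(\nu_n^2)$. Thus $(\Pi_0^{T_n}-c_0a_0^2)/\nu_n^2\to0$, which contradicts the failure of \eqref{one}.
\end{proof}

\section{Decomposition inside a cylinder}\label{S:local}
The following result is the core of the paper. Note that it assumes no bound on the norm.

\begin{thm}\label{T:local}
Let $w_n$ be solutions on $[-3R_n,3R_n]$. Assume that $\eta(w_n,R_n)\to0$ and that $E_n:=E_{0,R_n}[w_n](0)$ is bounded from above. Then, along a subsequence, there exist $J\geq0$, $Q_j\in\ZZZ$ and $\lambda_{1,n}\ll\dots\ll\lambda_{J,n}\ll R_n$ such that
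$$\Big\|w_n(0)-\sum_{j=1}^Jr^\alpha(Q_j)_{(\lambda_{j,n})}\Big\|_{0,R_n}\to0,\qquad E_n\to\sum_{j=1}^JE(Q_j).$$
\end{thm}

Here the sum is regarded as a function independent of $t$. We extract the bubbles one at a time, starting with the largest.

\begin{prop}\label{P:neck}
There are $\delta,C_0>0$ with the following property. Under the assumptions of Theorem \ref{T:local}, suppose that $R_n=2^{L_n}\to\infty$ and that $|w_n|\leq\delta$ for $1\leq r\leq R_n$, $|t|\leq2r$. Then $\liminf E_n\geq-C_0$. Along a subsequence, there exist $Q\in\ZZZ\cup\{0\}$ and $R_n'\to0$ such that, with $Z=r^\alpha Q$, we have $w_n\to Z$ locally uniformly on $\RR\times(0,\infty)$ and
$$\|w_n(0)-Z\|_{R_n',R_n}\to0,\qquad\eta(w_n,R_n')\to0.$$
\end{prop}

\begin{proof}
We write $\eta_n=\eta(w_n,R_n)$ and take $\delta\leq\min(\delta_0,\delta_1)$. From Step 2 on, constants may depend on $\sup E_n$, but never on $n$ or $k$.

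\smallskip
\emph{Step 1. Averaged bounds.} Let $T\in[1,R_n]$ and $\lambda=T/\Lambda$. By \eqref{point}, Lemma \ref{L:side} applies with $r_0=l=T$, $\beta=1/\Lambda$ and $\nu\leq C(\delta+\eta_n)$. Together with \eqref{G}, it shows that for $|t|\leq T$,
$$\sup_{\lambda\leq r\leq T}|w_n(t,r)|+\|w_n(t)\|_{\lambda,T}\leq C(\delta+\eta_n).$$
The energy flux through $r=T$, $|t|\leq T$, is at most $C(\delta+\eta_n)^2$. We fix $\delta$ so that, for large $n$, these two bounds are at most $\delta_0$. Since $e\geq0$ where $|w_n|\leq\delta_0$,
$$E_{0,\lambda}(t)\leq E_{0,T}(t)\leq E_{0,T}(0)+1\leq E_n+1,\qquad|t|\leq T.$$
Lemma \ref{L:apriori} gives $E_n\geq-C_0$ and
\begin{equation}\label{AP}
\int_{-\lambda}^\lambda\|w_n(t)\|^2_{0,\lambda}dt\leq C\lambda,\qquad1\leq\lambda\leq R_n/\Lambda.
\end{equation}

\smallskip
\emph{Step 2. The two-sided Morawetz estimate.} For $k\geq2$, let
$$X_n(k)=2^{-3k}\int_{|t|\leq2^k}\int_0^{2^{k-1}}\big(4^k|\partial_tw_n|^2+r^2|\partial_rw_n|^2\big)r\,dr\,dt+\sum_{j\geq k}a_{n,j}^2.$$
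We prove that there is an integer $b'\geq2$ such that, for each fixed $k$, as $n\to\infty$,
\begin{equation}\label{main}
X_n(k)\leq C4^{-k}\Big(1+\sum_{0\leq j<k+b'}4^ja_{n,j}^2\Big)+o(1).
\end{equation}

Let $\lambda_n=R_n/\Lambda$. By \eqref{AP} there is $t_n\in[\lambda_n/2,\lambda_n]$ with $\|w_n(\pm t_n)\|_{0,\lambda_n}\leq C$. We apply Lemma \ref{L:mor} on $[0,t_n]$ to $w_n(t)$ and to $w_n(-t)$, with $T=2^k$ and with $T=2^{k+1}$, and add the four identities. We drop the index $n$ from $w_n$ and $a_{n,j}$. There are four kinds of terms.

\emph{Bulk terms.} For $0\leq t\leq2^k$ and $r\leq2^{k-1}$, we have $\rho\leq3\cdot2^k$. On this set, $2^kw_t$ and $rw_r$ are bounded combinations of $(t+2^k)w_t+rw_r$ and $(t+2^{k+1})w_t+rw_r$. So the bulk terms control the double integral in $X_n(k)$.

\emph{Final terms.} At time $t_n$ we have $|A|+|B|\leq Cr/\lambda_n$. By \eqref{sob}, the region $r\leq\beta\lambda_n$ contributes $O(\beta)$. By \eqref{outer}, the rest contributes $o(1)$. Since $\beta$ is arbitrary, $\PP_T(t_n)\to0$.

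\emph{Initial terms.} The terms $Bw_t\cdot w_r$ of the two time directions cancel. There remains $2\int_0^{T/2}Ae\,r\,dr$ at $t=0$, where $0\leq A\leq Cr^2/T^2$ and $|A_r|\leq Cr/T^2$. By \eqref{point}, the region $r\geq1$ contributes at most $C4^{-k}\sum_{j\leq k}4^j\hat a_j^2+o(1)$.

Near the axis, freeze $A$ at $t=0$. Then $\frac d{dt}\int\chi Ae\,r\,dr=-\int(\chi A)_r\,w_t\cdot w_r\,r\,dr$. We integrate this from $0$ to a time $t\in[0,2]$ at which $\|w(t)\|_{0,2}\leq C$. By \eqref{AP} and \eqref{sob}, we get $|\int\chi Ae(0,r)\,r\,dr|\leq C4^{-k}$.

\emph{Lateral terms.} The lateral line meets only blocks with $j\geq k-1$. By \eqref{point}, those with $j<k+b$ contribute at most $C\sum_{k-1\leq j<k+b}\hat a_j^2+o(1)$ in absolute value. For $j\geq L_n-b$, \eqref{outer} gives $a_j\to0$, so these blocks contribute $o(1)$. The other blocks are fully crossed, because $2^b\geq4\Lambda$. By Lemma \ref{L:flux}, the lateral term of each identity is therefore at least
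$$\frac{c_0}2\sum_{j\geq k}a_j^2-C\sum_{k-1\leq j<k+b}\hat a_j^2-o(1).$$

Collecting these estimates,
$$X_n(k)\leq C4^{-k}\Big(1+\sum_{0\leq j<k+b}4^j\hat a_j^2\Big)+o(1).$$
By Cauchy--Schwarz, $\hat a_j^2\leq C\sum_{i\geq j}2^{(j-i)/2}a_i^2$. Hence, for $b'\geq b$,
$$4^{-k}\sum_{j<k+b}4^j\hat a_j^2\leq C4^{-k}\sum_{i<k+b'}4^ia_i^2+C4^b2^{(b-b')/2}X_n(k).$$
Taking $b'$ large, we absorb the last term and obtain \eqref{main}.

\smallskip
\emph{Step 3. The tail is negligible.} After extraction, $a_{n,j}$ converges for each $j$. From now on $a_j$ denotes its limit. Let
$$X_k=\limsup_nX_n(k),\qquad Y_k=1+\sum_{0\leq j<k}4^ja_j^2.$$
By \eqref{main},
\begin{equation}\label{XY}
\sum_{j\geq k}a_j^2\leq X_k\leq C4^{-k}Y_{k+b'}\leq C.
\end{equation}
In particular $a_k\to0$. We claim that for every $\eps>0$,
\begin{equation}\label{gain}
a_k^2\leq\eps X_k\quad\text{for all large }k.
\end{equation}

If not, $a_{k_i}^2>\eps X_{k_i}$ along a sequence $k_i\to\infty$. Then $\nu_i=(2X_{k_i})^{1/2}$ is positive and tends to $0$. Choose $n_i$ so large that
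$$X_{n_i}(k_i)\leq\nu_i^2,\qquad a_{n_i,k_i}\geq a_{k_i}/2,\qquad\eta_{n_i}\leq\nu_i/i,\qquad L_{n_i}\geq k_i+i.$$
Lemma \ref{L:lin} applies to $w_{n_i}(2^{k_i}t,2^{k_i}r)$. The limit $P$ is not identically zero on $\BB_0$. By lower semicontinuity,
$$\int_{-1}^1\int_0^{1/2}|P_r|^2r^3dr\,dt\leq1.$$
By equivalence of norms on polynomials, the leading coefficient $p$ of $P$ satisfies $\int_0^{1/2}|p'|^2r^3dr<\infty$. But $p=cr^{-\alpha}$ with $c\neq0$, by \eqref{lead}, and $\int_0^{1/2}r^{1-2\alpha}dr=\infty$ because $\alpha\geq1$. This proves \eqref{gain}.

\smallskip
\emph{Step 4. The kinetic energy vanishes.} Let $y_i=Y_{ib'}$, so that $1\leq y_i\leq C4^{ib'}$. By \eqref{XY} and \eqref{gain}, for all large $i$,
$$y_{i+1}\leq y_i+4^{-b'-1}y_{i+2}.$$
If $y_{i+1}\geq2y_i$ for such an $i$, then $y_{i+2}\geq2\cdot4^{b'}y_{i+1}$. This propagates to all larger indices and contradicts $y_i\leq C4^{ib'}$. So $y_{i+1}\leq2y_i$ for large $i$. Since $b'\geq2$, we get $Y_k\leq C2^{k/2}$, and \eqref{XY} yields
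\begin{equation}\label{decay}
X_k\leq C2^{-3k/2}.
\end{equation}
Consequently
$$\limsup_n\int_{|t|\leq2^k}\int_0^{2^{k-1}}|\partial_tw_n|^2r\,dr\,dt\leq2^kX_k\leq C2^{-k/2}.$$
The left side is nondecreasing in $k$, so it is zero for every $k$.

\smallskip
\emph{Step 5. Strong convergence.} By \eqref{AP}, $w_n$ is bounded in $H^1_{loc}(\RR\times(0,\infty))$. After extraction, it converges in $L^p_{loc}$ for all $p<\infty$. By Step 4 the limit $Z$ is independent of $t$. It solves \eqref{w}, and $\|Z\|_{0,\infty}<\infty$ by \eqref{AP}. Since $C_c^\infty(\RR^N\setminus\{0\})$ is dense in $\dot H^1$, we have $Q=r^{-\alpha}Z\in\ZZZ\cup\{0\}$.

Let $\psi_n=r^{1/2}(w_n-Z)$. Then $\psi_n$, $\partial_t\psi_n$ and $(\partial_{tt}-\partial_{rr})\psi_n$ tend to $0$ in $L^2_{loc}$. Multiplying the last expression by a cut-off times $\psi_n$, we see that $\partial_r\psi_n\to0$ in $L^2_{loc}$. Now write \eqref{char} for $\psi_n$ and average it in $r'$. This shows that the first derivatives of $\psi_n$ tend to $0$ in $L^2$ on horizontal and vertical segments, uniformly in compact sets. In particular $w_n\to Z$ locally uniformly.

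By \eqref{point} and \eqref{decay},
$$\limsup_n\|w_n(0)\|^2_{2^k,R_n}\leq CX_k\to0\qquad(k\to\infty).$$
So, for each $\beta>0$, we have $\|w_n(0)-Z\|_{\beta,R_n}\to0$ and $\eta(w_n,\beta)\to\eta(Z,\beta)$. Finally $\int_0^\infty\eta(Z,\beta)^2d\beta/\beta=6\|Z\|^2_{0,\infty}$ is finite, so $\eta(Z,\beta)\to0$ along some sequence $\beta\to0$. A diagonal argument gives $R_n'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
Let $L_n\in\mathbb N\cup\{\infty\}$ be the largest value such that $|w_n|\leq\delta$ for $2^{-L_n}R_n\leq r\leq R_n$, $|t|\leq2r$. By \eqref{outer}, $L_n\to\infty$. After extraction, we are in one of two cases.

\emph{Case 1: $L_n=\infty$ for all $n$.} We replace $L_n$ by an integer, at least $n$, so large that $\lambda_n=2^{-L_n}R_n$ satisfies $\|w_n(0)\|_{0,n\lambda_n}\leq1/n$. We apply Proposition \ref{P:neck} to $w_n(\lambda_nt,\lambda_nr)$. Necessarily $Q=0$, and so $\|w_n(0)\|_{0,R_n}\to0$.

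\emph{Case 2: $L_n<\infty$ for all $n$.} We apply Proposition \ref{P:neck} to $w_n(\lambda_nt,\lambda_nr)$, with $\lambda_n=2^{-L_n}R_n$. This function exceeds $\delta$ in norm somewhere in $\{1/2\leq r\leq1,\ |t|\leq2\}$, so $Q\neq0$. On $[\lambda_nR_n',R_n]$, the solution at $t=0$ equals the bubble $r^\alpha Q_{(\lambda_n)}$ up to $o(1)$. The norm of this bubble outside the interval tends to $0$. The assumptions of the theorem hold again with $R_n$ replaced by $\lambda_nR_n'$. By \eqref{sob}, $E_n$ is replaced by $E_n-E(Q)+o(1)$.

We iterate. At every stage $\liminf E_n\geq-C_0$. By \eqref{EQ}, Case 2 can occur only finitely many times, and the procedure ends with Case 1.
\end{proof}

\section{Soliton resolution along every sequence of times}\label{S:seq}
We prove Theorem \ref{T:seq}. Let $R(t)=\ell(t)/5$. We will construct $\vec v$ such that, as $t\to T_+$,
\begin{equation}\label{goal}
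\begin{gathered}
\eta\big(w(t+\cdot),R(t)\big)\to0,\qquad E_{0,R(t)}(t)\to E_*,\\
\|r^\alpha(u-v)(t)\|_{R(t),\infty}+\|r^\alpha v(t)\|_{0,R(t)}\to0,
\end{gathered}
\end{equation}
where the norms are computed with the two components of $\vec v$. Theorem \ref{T:local}, applied to $w(t_n+\cdot)$, then gives \eqref{seq}. Boundedness follows, since every sequence $\vec u(t_n)$ has a bounded subsequence.

\subsection{Propagation of smallness into a cone}
\begin{lem}\label{L:cone}
Let $A_0\geq0$ and $\xi=t-r+A_0$. Suppose that
$$\DD=\{t\leq t_1,\ t+r\geq\sigma_0,\ 0\leq\xi\leq\min(\xi_1,20r)\}$$
is a compact subset of $\{r>0\}$ on which $w$ is a solution. Let $\Gamma(\xi)=|\phi^-(t_1,t_1+A_0-\xi)|$. Assume that $|w|\leq\eps$ on $\DD\cap\{\xi=0\}$, and that $\int_0^\xi\Gamma\leq\eps\sqrt r$ on $\DD$. If $\eps$ is small enough, then $|w|\leq C\eps$ on $\DD$. The constants do not depend on $\DD$.
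\end{lem}
\begin{proof}
From a point of $\DD$, the forward outgoing characteristic reaches $t=t_1$ inside $\DD$, and the backward incoming one reaches $\xi=0$ inside $\DD$. Along both, $r$ increases and $\xi/r$ does not increase. The function $M(\theta)=\sup_{\DD\cap\{\xi\leq\theta r\}}|w|$ is thus continuous.

As long as $M\leq1$, \eqref{char} gives $|\phi^-|\leq\Gamma(\xi)+Cr^{-1/2}M(\xi/r)$. Integrating along the incoming characteristic, we obtain $M(\theta)\leq C\eps+C\int_0^\theta M$ for $\theta\leq20$. We conclude by Gronwall's lemma.
\end{proof}

\subsection{Global solutions}\label{sub:global}
We use the following result of Friedlander, in the form given in \cite[Theorem 2.1]{DKM19}.

\begin{extB}
For each $G\in L^2(\RR,\RR^m)$ there is a radial free wave $v$ with data in $\HH$ such that, in $L^2((0,\infty),dr)$ as $t\to\infty$,
$$r^{\frac{N-1}2}\big(v_t,\ v_r,\ v/r\big)=\tfrac12\big(G(t-r),\ -G(t-r),\ 0\big)+o(1).$$
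\end{extB}

\emph{Step 1. A bounded sequence.} By Lemma \ref{L:ext},
\begin{equation}\label{far}
\lim_{A_0\to\infty}\ \sup_{t\geq0}\|w(t)\|_{t+A_0,\infty}=0.
\end{equation}
Suppose that $\|\vec u(t)\|_\HH\to\infty$. Then \eqref{levine} with $\lambda=2t$ gives $y''\geq(1+\gamma)y'^2/y+1$ for large $t$. So $y^{-\gamma}$ is positive, concave and strictly decreasing on a half-line, which is absurd. Hence $\vec u(s_n)$ is bounded along some sequence $s_n\to\infty$.

\emph{Step 2. Smallness away from the axis.} We show that
\begin{equation}\label{mu}
\mu(\rho):=\sup\{|w(t,r)|:\ r\geq\rho,\ 0\leq t\leq10r\}\to0\qquad(\rho\to\infty).
\end{equation}
Let $\eps>0$ be small. By \eqref{far}, choose $A_0$ so that $|w|\leq\eps$ for $r\geq t+A_0$. The functions $\Gamma_n(\xi)=|\phi^-(s_n,s_n+A_0-\xi)|$, $0<\xi<s_n$, extended by $0$, are bounded in $L^2(0,\infty)$. Let $\Gamma_\infty$ be a weak limit of a subsequence. Since $\Gamma_\infty\in L^2$, there is $r_*>A_0$ such that $\int_0^{20r}\Gamma_\infty\leq\eps\sqrt r/2$ for $r\geq r_*$.

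Take $\sigma_0=22r_*$, which ensures $r\geq r_*$ on $\DD$. For any fixed $\xi_1$, the primitives of $\Gamma_n$ converge uniformly on $[0,\xi_1]$. So Lemma \ref{L:cone} applies with $t_1=s_n$ for large $n$. Letting $n\to\infty$ and then $\xi_1\to\infty$, we get $|w|\leq C\eps$ on $\{t+r\geq\sigma_0,\ 0\leq\xi\leq20r\}$. This proves \eqref{mu}.

\emph{Step 3. The radiation.} By \eqref{char} and \eqref{mu}, the limit $G(\sigma)=\lim_{s\to\infty}\phi^-(\sigma+s,s)$ exists for almost every $\sigma$. Fatou's lemma at the times $s_n$ shows that $G\in L^2(\RR)$. For large $r$ and $0\leq t\leq10r$,
\begin{equation}\label{rad}
|\phi^-(t,r)-G(t-r)|+|\phi^+(t,r)-\phi^+(0,t+r)|\leq Cr^{-1/2}\mu(r).
\end{equation}
On the segment $r=R(t)$, $|t'-t|\leq3R(t)$, we have $t'\leq8r$ and $t'\pm r\geq t/5$. So \eqref{rad} gives the first limit in \eqref{goal}.

Let $v$ be given by Theorem B. We use \eqref{rad} for $t/5\leq r\leq2t$ and \eqref{far} for $r\geq2t$. They show that $u$ has the same asymptotics as $v$ on $r\geq t/5$. Since $\|G\|_{L^2(4t/5,\infty)}\to0$, the last limit in \eqref{goal} follows. By \eqref{mu}, $\int_{R(t)}^\infty|F(w)|dr/r\to0$. Hence $E_{R(t),\infty}(t)\to\frac12\|\vec v(0)\|_\HH^2$, which completes the proof of \eqref{goal}.

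\subsection{Finite time}
We replace $t$ by $T_+-t$. Thus $w$ is a solution on $(0,t_0]$, and $\|w(s_n)\|_{0,\infty}\leq M_0$ along a sequence $s_n\to0$.

\emph{Step 1. The limit at $t=0$.} For $c\in[0,1/2]$, let $M_n(c)$ be the supremum of $|w|$ on $\{s_n\leq t\leq t_0,\ t-s_n\leq cr\}$. It is continuous in $c$, because $\vec u\in C^0([s_n,t_0],\HH)$. D'Alembert's formula from the time $s_n$ gives
$$M_n(c)\leq CM_0+Cc^2\big(M_n(c)+M_n(c)^{2q-1}\big).$$
So $M_n(c)\leq2CM_0$ for some $c>0$ independent of $n$, and $w$ is bounded on $\{0<t\leq cr\}$.

By \eqref{char}, $\phi^\pm(t)$ and $\phi(t)$ converge in $L^2_{loc}(0,\infty)$ as $t\to0$. Lemma \ref{L:ext}, applied from $t_0$, controls large $r$. Therefore $\vec u(t)$ converges, in the norm $\|\cdot\|_{r_1,\infty}$ for every $r_1>0$, to a limit $\vec v$. By Fatou's lemma, $\vec v\in\HH$. We use $\vec v$ to define $w$ and $\phi^\pm$ at $t=0$. Applying Lemma \ref{L:ext} from times tending to $0$, and then letting $r_1\to0$, we obtain for small $r_2$
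\begin{equation}\label{tip}
\|w(t)\|_{t,r_2-t}\leq C\|w(0)\|_{0,r_2},\qquad0<t\leq r_2/4.
\end{equation}

\emph{Step 2. Smallness near the tip.} By \eqref{tip} and \eqref{sob}, $w\to0$ as $(t,r)\to(0,0)$ within $t\leq r$. Let $\eps>0$ be small and $A_0=0$. Choose $t_1$ so that $|w(t,t)|\leq\eps$ for $t\leq t_1$, and then $\xi_1<t_1$ so that $\|\Gamma\|_{L^2(0,\xi_1)}\leq\eps/5$. Lemma \ref{L:cone} applies for every $\sigma_0>0$. We conclude that $w\to0$ as $(t,r)\to(0,0)$ within $t\leq10r$. In particular $w$ is bounded on $\{t\leq10r\}$.

\emph{Step 3. Conclusion.} By \eqref{char} and dominated convergence, as $(t,r)\to(0,0)$ within $t\leq10r$,
$$\phi^-(t,r)=\phi^-(t_0,t_0-t+r)+o(r^{-1/2}),\qquad\phi^+(t,r)=\phi^+(0,t+r)+o(r^{-1/2}).$$
The main terms are fixed $L^2$ functions, whose norms on shrinking intervals tend to $0$. Hence $\eta(w(t+\cdot),t/5)\to0$ and $\|w(t)\|_{t/5,t}\to0$. Together with \eqref{tip} and Step 1, this gives the last limit in \eqref{goal}. By \eqref{sob}, $E_{t/5,\infty}(t)\to E(\vec v)$. So \eqref{goal} holds, and Theorem \ref{T:seq} is proved.\qed

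\section{Proof of the rigidity theorem}\label{S:rig}
\subsection{Potential nonlinearities}
Let $u$ be as in Theorem \ref{T:rig}(1). We apply Subsection \ref{sub:global} in both time directions. The assumption means that both functions $G$ vanish. By \eqref{char} and \eqref{mu}, we have $|w|+r^{1/2}|\phi^\pm|\to0$ as $r\to\infty$, uniformly for $|t|\leq3r$. So $\eta(w,R)\to0$ as $R\to\infty$.

Theorem \ref{T:local} applies to the constant sequence $w_n=w$, with $R_n=n$. The bubbles have no time derivative, so $\partial_tu(0)=0$. The assumption is invariant under time translation, hence $\partial_tu\equiv0$.\qed

\subsection{General cubic nonlinearities in dimension four}
Here $\alpha=1$ and $\kappa=3/4$. The second equation in \eqref{w} and formula \eqref{char} do not use the potential. For $r>R$, let $M_k(r)=r^k\sup_{|t|<r-R}|\partial_t^kw(t,r)|$, $k=0,1,2$.

\emph{Step 1. Integral inequalities.} We have $|w(t,r)|^2\leq C\int_{|x|>r}|\nabla u(t)|^2$. So $M_0$ is bounded and tends to $0$ at infinity. Letting $r'\to\infty$ in \eqref{char} and using the assumption, we get
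$$\phi^\pm(t,r)=\mp\int_r^\infty h\big(t\mp(s-r),s\big)ds.$$
Thus $w$ is $C^1$, $M_1$ is bounded and tends to $0$, and
$$\phi_t(t,r)=\frac12\int_r^\infty\big[h(t+s-r,s)-h(t-s+r,s)\big]ds.$$
Since $|h_t|\leq s^{-5/2}(\frac34+CM_0^2)M_1$, we can differentiate this formula in $t$, and $M_2$ is bounded. We apply the mean value inequality to $h$ in the formula itself, and to the linear part of $h_t$ in the differentiated formula. This gives
\begin{align}
M_1(r)&\leq z(r):=r^{1/2}\int_r^\infty(s-r)s^{-5/2}\big(\tfrac34+CM_0^2\big)M_1\,ds,\label{M1}\\
M_2(r)&\leq\tfrac34r^{3/2}\int_r^\infty(s-r)s^{-7/2}M_2\,ds+Cr^{3/2}\int_r^\infty s^{-5/2}M_0^2M_1\,ds.\label{M2}
\end{align}

\emph{Step 2. Square integrability.} We have $M_1\leq r|w_t(0,r)|+M_2$ and $M_0\leq|w(0,r)|+M_1$. The two functions evaluated at $t=0$ are in $L^2(dr/r)$. The operators in \eqref{M2} are convolutions in $\log r$ with positive integrable kernels, and the first kernel has mass $1/5$.

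On a half-line $(R_1,\infty)$ where $M_0$ is small, we thus have $M_2\leq\mathcal AM_2+g$. Here $g\in L^2(dr/r)$, and $\mathcal A$ is a positive operator of norm at most $1/2$ on both $L^\infty$ and $L^2(dr/r)$. Iterating, we find that $M_2$, and hence $M_1$ and $M_0$, belong to $L^2((R_1,\infty),dr/r)$.

\emph{Step 3. Conclusion.} Let $\sigma=\log r$. By \eqref{M1},
$$z_{\sigma\sigma}-2z_\sigma+\tfrac34z=\big(\tfrac34+CM_0^2\big)M_1\leq\big(\tfrac34+CM_0^2\big)z,$$
and $z,z_\sigma\to0$ at infinity. Integrating from infinity gives $2z-z_\sigma\leq C\int_\sigma^\infty M_0^2z$. A second integration, with the factor $e^{-2\sigma}$, gives $z\leq C\int_\sigma^\infty M_0^2z$. Since $z$ is bounded and $M_0^2$ is integrable at $\sigma=+\infty$, Gronwall's lemma yields $z=0$. So $M_1=0$.\qed

\section{Continuous-in-time soliton resolution}\label{S:cont}
We prove Theorem \ref{T:cont}. For $g\in\dot H^1\setminus\{0\}$, let
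$$\Theta(g,\lambda)=\int\frac\lambda{\lambda+|x|}|\nabla g|^2dx,\qquad\Theta'(g,\lambda)=\int\frac{\lambda|x|}{(\lambda+|x|)^2}|\nabla g|^2dx.$$
As $\lambda$ goes from $0$ to $\infty$, $\Theta$ increases strictly from $0$ to $\|\nabla g\|_{L^2}^2$. The function $\Theta'$ is positive and tends to $0$ at both ends. Each element of $\ZZZ$ therefore has exactly one rescaling in
$$K=\{Q\in\ZZZ:\ \Theta(Q,1)=\tfrac12\|\nabla Q\|^2_{L^2}\}.$$
We normalize all the profiles so that they belong to $K$.

\subsection{Compactness of $K$}
Let $Q^n\in K$. By \eqref{A2} we may assume that $E(Q^n)$ is constant. Choose $R_n$ such that $\eta(r^\alpha Q^n,R_n)+\|r^\alpha Q^n\|_{R_n,\infty}\to0$. Theorem \ref{T:local} decomposes a subsequence of $Q^n$ into $J$ bubbles, whose energies add up to $E(Q^n)$. By \eqref{EQ} and \eqref{A3}, $J=1$. So $Q^n=Q_{(\lambda_n)}+o(1)$ with $Q\in K$, and the normalization forces $\lambda_n\to1$.

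\subsection{Conservation of the energies of the bubbles}
We may assume $E_*>0$. Let $g(t)=u(t)-v(t)$. By Theorem \ref{T:seq}, $\|\nabla g(t)\|_{L^2}^2\to NE_*$. Fix $s\in(0,NE_*)$. For $t$ close to $T_+$, the equation $\Theta(g(t),\lambda)=s$ defines a continuous function $\lambda(t,s)$. Put $D_s(t)=\Theta'(g(t),\lambda(t,s))$.

Consider a sequence $t_n$ along which \eqref{seq} holds, and let $s_j=N\sum_{i\leq j}E(Q_i)$. After extraction, $\lambda(t_n,s)/\lambda_{j,n}\to l_j\in[0,\infty]$ for each $j$. At most one $l_j$ lies in $(0,\infty)$, and by decoupling of the scales
$$s=\sum_j\Theta(Q_j,l_j),\qquad D_s(t_n)\to\sum_j\Theta'(Q_j,l_j).$$
There are two possibilities.
\begin{itemize}
\item If $s$ is one of the $s_j$, then every $l_j$ is $0$ or $\infty$, and $D_s(t_n)\to0$.
\item If $s_{j-1}<s<s_j$, then $\Theta(Q_j,l_j)=s-s_{j-1}$. By \eqref{A2}, the numbers $s-s_{j-1}$ and $s_j-s$ take only finitely many values as the sequence varies. Since $K$ is compact, $\lim D_s(t_n)\geq c(s)>0$, with $c(s)$ independent of the sequence.
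\end{itemize}
The limit values of the continuous function $D_s$ as $t\to T_+$ form an interval. So the same possibility occurs for all sequences. As $s$ is arbitrary, the integer $J$ and the numbers $s_1<\dots<s_J$ do not depend on the sequence.

\subsection{End of the proof}
Let $\lambda_j(t)=\lambda(t,(s_{j-1}+s_j)/2)$. Along any sequence satisfying \eqref{seq}, the computation above and the definition of $K$ give $\lambda_j(t_n)/\lambda_{j,n}\to1$. Hence $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll\ell(t)$.

Let $\chi_0=0$, $\chi_J=1$, and $\chi_j=\chi\big(r/\sqrt{\lambda_j(t)\lambda_{j+1}(t)}\big)$ for $0<j<J$. Define continuous functions $U_j$, with values in $\dot H^1_{rad}$, by
$$(U_j(t))_{(\lambda_j(t))}=(\chi_j-\chi_{j-1})g(t).$$
The left sides add up to $g(t)$. Along any sequence satisfying \eqref{seq}, Hardy's inequality shows that $U_j(t_n)\to Q_j$. So the distance from $U_j(t)$ to the compact set $\{Q\in K:\ NE(Q)=s_j-s_{j-1}\}$ tends to $0$.

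Let $Q_j(t)$ be a nearest point of this set or, if $K$ is a neighbourhood retract, the image of $U_j(t)$ under the retraction. In both cases $\|U_j(t)-Q_j(t)\|_{\dot H^1}\to0$, and by \eqref{A2} we have $NE(Q_j(t))=s_j-s_{j-1}$ for $t$ close to $T_+$. Finally, the second component of $\vec u(t)-\vec v(t)$ tends to $0$ in $L^2$ by Theorem \ref{T:seq}. The proof is complete.\qed

\end{document}
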